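\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\UU}{{\mathcal U}}
\newcommand{\one}{{\mathbf 1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ld}{ld}
\DeclareMathOperator{\pr}{pr}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{notations}[lemma]{Notations}
\numberwithin{equation}{section}

\begin{document}

\title[Torelli results for large multiplicity]
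{Torelli results for semiquasihomogeneous singularities of large multiplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hertling conjectured that, within a $\mu$-homotopy class, an isolated hypersurface singularity is determined by its Brieskorn lattice, its Milnor lattice and its Seifert form. We prove this, in any number of variables, for the $\mu$-homotopy class of every quasihomogeneous singularity whose multiplicity is large compared with the multiplicities of the eigenvalues of its monodromy. The Hodge structure may have arbitrarily many moduli, and no member of the class is excluded. If the weights are reciprocals of integers, we also prove the stronger conjecture for marked singularities. In particular, both conjectures hold for the class of $x_0^{a_0}+\dots+x_n^{a_n}$ for a set of exponents of density one.
\end{abstract}

\maketitle
\tableofcontents

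\section{Introduction}\label{c1}

\subsection{Notions, conjectures and the main theorem}

By a \emph{singularity} we mean a holomorphic germ $f:(\C^{n+1},0)\to(\C,0)$, $n\geq1$, with an isolated critical point. We use the notations of Gauss and Hertling \cite{GH18}. The Milnor lattice $Ml(f)$ carries the Seifert form $L$, which determines the intersection form $I$ and the monodromy $M_h$. One puts $G_\Z=\Aut(Ml(f),L)$. The Brieskorn lattice $H_0''(f)$ consists of the sections $s[\omega]$ of the cohomology bundle which are given by the forms $\omega/df$.

Fix a singularity $f_0$. Its \emph{$\mu$-homotopy class} consists of all singularities which can be joined to it by a $\mu$-constant family. A \emph{marking} of a member $f$ is an isomorphism $(Ml(f),L)\to(Ml(f_0),L)$, taken up to sign. Hertling constructed a moduli space $M_\mu^{mar}(f_0)$ of marked singularities, a classifying space $D_{BL}(f_0)$ of Brieskorn lattices, and a $G_\Z$-equivariant period map
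\[
BL:M_\mu^{mar}(f_0)\to D_{BL}(f_0),
\]
which is an immersion \cite{He99}\cite{He02}\cite{He11}. The quotient $M_\mu(f_0)=M_\mu^{mar}(f_0)/G_\Z$ parametrizes right equivalence classes.

\begin{conjecture}\label{t1.1}
(a) \cite{He11} Different marked singularities have different images under $BL$.

(b) \cite{He93} Different points of $M_\mu(f_0)$ have different images in $D_{BL}(f_0)/G_\Z$.
\end{conjecture}

Concretely, let $g$ and $g'$ lie in the class of $f_0$, and let $T:Ml(g)\to Ml(g')$ be an isomorphism which respects the Seifert forms and the Brieskorn lattices. Part (b) says that $g=g'\circ\varphi$ for a coordinate change $\varphi$. Part (a) says that $\varphi$ can be chosen so that its action $\varphi_{hom}$ on homology is $\pm T$.

Both parts are known for modality at most two \cite{He93}\cite{He11}\cite{GH17}\cite{GH18}. The paper \cite{He98} treats cubics in $\C^4$ and Brieskorn--Pham singularities with pairwise coprime exponents. In these cases $G_\Z$ can be described explicitly, and the pure Hodge structures involved are rigid or vary in a half-plane or a ball. The introduction of \cite{GH18} asks for a more general method. The theorem below needs neither a description of $G_\Z$ nor a Hermitian symmetric period domain.

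\begin{theorem}\label{t1.2}
For all $n,r\geq1$ there is a number $m(n,r)$ with the following property. Let $f_0$ be a quasihomogeneous singularity in $n+1$ variables of multiplicity at least $m(n,r)$, such that each eigenvalue of $M_h$ has multiplicity at most $r$.

(a) In suitable coordinates, every singularity in the $\mu$-homotopy class of $f_0$ is semiquasihomogeneous with the weights of $f_0$.

(b) Conjecture \ref{t1.1} (b) holds for this class.

(c) If the weights are reciprocals of integers, then conjecture \ref{t1.1} (a) holds for this class as well.
\end{theorem}

\begin{corollary}\label{t1.3}
Fix $n\geq1$. Both parts of conjecture \ref{t1.1} hold for the $\mu$-homotopy class of $\sum_i x_i^{a_i}$ in the following cases.

(a) $a_i=dk_i$, where $d$ is arbitrary and the $k_i$ are pairwise coprime and sufficiently large in terms of $n$ and $d$.

(b) $(a_0,\dots,a_n)$ lies in a certain subset of $\Z_{\geq2}^{n+1}$ of natural density one.
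\end{corollary}

The class in (a) contains $F(x_0^{k_0},\dots,x_n^{k_n})$ for every form $F$ of degree $d$ whose restrictions to the coordinate subspaces are nonsingular. These principal parts have $\binom{n+d}{d}-n-1$ moduli. The case $d=1$ is the case of coprime exponents in \cite{He98}.

Conjecture \ref{t1.1} is not settled in general. For example, the theorem does not cover homogeneous singularities. We prove the marked version only for the weights in (c), and the proof gives no explicit value of $m(n,r)$.

The eigenspaces of $M_h$ are twisted homology groups of one hypersurface in a torus. The twists form a finite subgroup of a compact torus of characters, and this subgroup becomes dense as the multiplicity grows. The main argument has three parts.

\begin{list}{}{}
\item[(1)] After clearing a fixed denominator, $T$ is a matrix over an integral group ring whose values at all characters are bounded. By Parseval's identity it involves boundedly many group elements.
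\item[(2)] Therefore the relations between periods which $T$ provides extend from the finite subgroup to all characters.
\item[(3)] As functions of the character, the periods satisfy difference equations. These determine the polynomial.
\end{list}

The difficulty is to make (1) and (2) uniform up to the boundary of the moduli space.

The passage from bounded cyclotomic integers to a torus follows an idea which Dvornicich and Zannier \cite{DZ07} used for diophantine problems. The difference equations are those of $A$-hypergeometric functions \cite{GKZ90}\cite{Ad94}. For a single character, the estimate behind (1) is due to Bakker, Klingler and Tsimerman \cite{BKT20}, and we use their idea of testing degrees of polynomials along curves. Estimates in one variable with controlled constants are in \cite{SS22}. The treatment of the terms of higher weight refines the arguments in \cite{SaM91} and \cite{He98}.

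\subsection{Structure of the paper}

{\bf Section \ref{c2}} reduces the weight systems in theorem \ref{t1.2} to finitely many families of Laurent polynomials.

{\bf Section \ref{c3}} reviews the twisted homology of these families and carries out part (3).

{\bf Section \ref{c4}} proves the uniform statements near the boundary. Its main result is theorem \ref{t4.2}.

{\bf Section \ref{c5}} carries out the parts (1) and (2). Theorem \ref{t5.1} is the resulting Torelli theorem for quasihomogeneous singularities.

{\bf Section \ref{c6}} passes to Brieskorn lattices and proves theorem \ref{t1.2} and corollary \ref{t1.3}.

\section{Weight systems with small weights}\label{c2}

From now on $n$ and $r$ are fixed, and $E:=(2r)!$. We write $e_0,\dots,e_n$ for the unit vectors, $\one$ for their sum, and $\deg s:=s_0+\dots+s_n$.

\begin{definition}\label{t2.1}
(a) A vector $s\in\C^{n+1}$ is \emph{nonresonant} if $\deg s\notin\Z$ and $Es_l\notin\Z$ for all $l$.

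(b) A lattice $\Lambda$ is \emph{admissible} if $\Z^{n+1}\subset\Lambda\subset\frac1E\Z^{n+1}$ and $\deg\Lambda=\Z$. There are finitely many such lattices. For each of them put $A:=\{a\in\Lambda\cap\R_{\geq0}^{n+1}\mid\deg a=1\}$.

(c) Let $F(u)=\sum_{a\in A}c_ae^{a\cdot u}$ with $u\in\C^{n+1}$. For $J\subset\{0,\dots,n\}$ let $F_J$ be the sum of the terms with $a_l=0$ for all $l\notin J$. We call $F$ \emph{nondegenerate} if no $F_J$ with $J\neq\emptyset$ has a critical point. In particular, then $c_{e_l}\neq0$ for all $l$.

(d) A weight system $w=(w_0,\dots,w_n)$ is \emph{$\varepsilon$-small} if all $w_i\leq\varepsilon$ and if it belongs to a quasihomogeneous singularity of weighted degree $1$ whose monodromy eigenvalues have multiplicities at most $r$.
\end{definition}

Throughout, $\varepsilon$ is sufficiently small in terms of $n$ and $r$. A quasihomogeneous singularity contains for each $i$ a monomial $x_i^{p_i}x_{j(i)}$, since otherwise the $x_i$-axis would be critical. So a large multiplicity forces all weights to be small.

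Let $w$ be $\varepsilon$-small and write $w(b)=\sum w_ib_i$. Put $v_i:=p_ie_i+e_{j(i)}$. If all $1/w_i$ are integers, we take $j(i)=i$. The numbers $p_i=(1-w_{j(i)})/w_i$ are large, so the $v_i$ form a basis of $\Q^{n+1}$. Let $\sigma(b)$ be the coordinate vector of $b$ in this basis. Then $\deg\sigma(b)=w(b)$. Define
\[
S:=\sigma(\Z^{n+1}),\qquad \Lambda_w:=\{s\in S\mid \deg s\in\Z\}.
\]
We use logarithmic coordinates $u$ on $(\C^*)^{n+1}$ with $x^b=e^{\sigma(b)\cdot u}$.

\begin{lemma}\label{t2.2}
(a) $\Lambda_w$ is admissible.

(b) For $b\in\Z_{\geq0}^{n+1}$ one has $\|\sigma(b)\|_1\leq2w(b)$. The map $\sigma$ identifies the monomials of weighted degree $1$ with the set $A$ of $\Lambda_w$. Different monomials of weighted degree less than $1/(4E)$ have different weighted degrees.

(c) Every quasihomogeneous singularity $f$ with weights $w$ becomes a nondegenerate function $F(u)$.

(d) Every monomial is a product $x^bx^{b'}$ of monomials such that $\sigma(b+\one)$ and $\sigma(b'+\one)$ are nonresonant.
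\end{lemma}

{\bf Proof:}
(a) The index $[S:\Lambda_w]$ is the common denominator $D$ of the weights. As $M_h^D=\id$, we have $\mu\leq rD$. Moreover
\[
[S:\Z^{n+1}]=|\det(v_i)|\leq\prod(p_i+1)\leq2\prod(1/w_i-1)=2\mu .
\]
So $[\Lambda_w:\Z^{n+1}]\leq2r$.

(b) The equations $p_i\sigma(e_i)=e_i-\sigma(e_{j(i)})$ give first $\max_i\|\sigma(e_i)\|_1\leq2\varepsilon$, and then
\[
\|\sigma(e_i)\|_1\leq2w_i,\qquad \sigma_l(e_i)\geq-3\varepsilon w_i .
\]
If $x^b$ has weighted degree $1$, then $\sigma_l(b)$ lies in $\frac1E\Z$ and is at least $-3\varepsilon$. So it is nonnegative. Conversely, an integral convex combination of the $v_i$ has nonnegative entries. The last claim holds because nonzero elements of $\Lambda_w$ have norm at least $1/E$.

(c) Suppose that $F_J$ has a critical point $x\in(\C^*)^{n+1}$. For $l\notin J$, the exponent of $x_l$ in a term of $F_J$ is the sum of the $a_i$ with $i\in J$ and $j(i)=l$. These exponents are integers, and their sum is at most $1$. Hence
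\[
F_J=F_{J_0}(x_J)+\sum_{l\notin J}x_lf_l(x_J),\qquad J_0:=\{i\in J\mid j(i)\in J\},
\]
and the terms of $x_lf_l$ have $a_i=0$ for $i\in J_0$. Differentiation by $x_l$ gives $f_l(x_J)=0$. Differentiation by the $u_i$ with $i\in J_0$ gives $dF_{J_0}(x_J)=0$. So $(x_J,0)$ is a critical point of the polynomial $F_J$. Every other term of $f$ has $a_l\geq1/E$ for some $l\notin J$. It is divisible by $x_l^2$, because $p_l\geq2E$. Thus $f$ has a nonzero critical point, which is impossible.

(d) For $s\in S$ the condition $\deg s\notin\Z$ follows from the other conditions, by (a). If the entries of $b$ lie in $[1,n+2]$, then $\sigma(b)$ is small, and $b_l=p_l\sigma_l(b)+\sum_{j(i)=l}\sigma_i(b)$ shows
\begin{equation}\label{2.1}
0<\sigma_l(b)<1/E .
\end{equation}
Given $x^c$, let $J=\{i\mid c_i>n\}$, let $b$ run through $\{0,\dots,n+1\}^J$, and put $b'=c-b$. By \eqref{2.1}, $\sigma(b+\one)$ is always nonresonant. Fix $l$. If $\sigma_l(e_i)=0$ for all $i\in J$, then $E\sigma_l(b'+\one)\notin\Z$, again by \eqref{2.1}. Otherwise some such $\sigma_l(e_i)$ is small and nonzero, and $E\sigma_l(b'+\one)\in\Z$ holds for at most a fraction $1/(n+2)$ of the $b$. There are only $n+1$ indices $l$. \hfill$\Box$

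\section{Twisted periods of hypersurfaces in a torus}\label{c3}

Fix an admissible lattice $\Lambda$ and put $\rho:=[\Lambda:\Z^{n+1}]$. The nondegenerate $F$ form a Zariski open set $U\subset\C^A$. Define
\[
\widetilde Z_F:=\{u\mid F(u)=1\},\qquad Z_F:=\widetilde Z_F/2\pi i\Lambda^\vee,\qquad H_F:=H_n(\widetilde Z_F,\Z).
\]
The Laurent polynomial $F-1$ is nondegenerate for its Newton polytope, which is the simplex with vertices $0,e_0,\dots,e_n$. So the $H_F$ form a local system over $U$ of modules over $R:=\Z[\Lambda^\vee]$. They carry the sesquilinear pairing
\[
\langle\gamma,\gamma'\rangle:=\sum_{g\in\Lambda^\vee}I(\gamma,g\gamma')\,g\in R .
\]
We regard $g\in\Lambda^\vee$ as the function $e^{2\pi i\,g\cdot s}$ of $s\in\C^{n+1}/\Lambda$. Put
\[
t_l:=e^{2\pi iEs_l},\qquad \Delta_0:=(1-e^{2\pi i\deg s})\prod_l(1-t_l)\in R .
\]
Then $s$ is nonresonant if and only if $\Delta_0(s)\neq0$. Let $V_{F,s}:=H_F\otimes_{R,s}\C$. The periods
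\[
\Pi_F(\gamma,s):=\int_\gamma e^{s\cdot u}\,\frac{du_0\cdots du_n}{dF}
\]
are entire functions of $s$. For $b\in\Lambda$, $\Pi_F(\cdot,s+b)$ is a linear form on $V_{F,s}$.

\begin{lemma}\label{t3.1}
(a) $H_F[1/\Delta_0]$ is projective of rank $\rho$ over $R[1/\Delta_0]$, and the pairing is perfect on it. For nonresonant $s$, the space $V_{F,s}$ is the $n$-th homology, ordinary or Borel--Moore, of $Z_F$ with coefficients in the rank one local system given by $s$.

(b) For rational nonresonant $s$, the $V_{F,s}$ form a complex direct summand of a polarized rational variation of Hodge structure over $U$. It is polarized by the hermitian form $Q:=i^n\langle\cdot,\cdot\rangle(s)$. Denote the Hodge metric by $h_{F,s}$. For fixed $F$ and $\gamma\in H_F$, the number $h_{F,s}(\gamma,\gamma)$ is bounded independently of $s$.
\end{lemma}

{\bf Proof:}
(a) Consider a rank one local system over a residue field of $R[1/\Delta_0]$. The closure of $Z_F$ in the toric variety of the simplex is transversal to all orbits. Each boundary point lies on a toric divisor, and the monodromy around this divisor is nontrivial. So the cohomology of the trace of $Z_F$ on a small neighborhood of a boundary point vanishes. Hence ordinary and Borel--Moore homology agree. As $Z_F$ is smooth and affine, they are concentrated in degree $n$. Their dimension is $|\chi(Z_F)|=\rho$ \cite{Kh78}. The chain complex of $\widetilde Z_F$ is homotopy equivalent to a finite free complex over $R$. So base change and Poincar\'e duality give (a).

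(b) Let $Y\to Z_F$ be the cyclic covering defined by $s$, and let $\overline Y$ be its closure in a smooth projective toric variety whose fan refines that of the simplex. These $\overline Y$ form a smooth family over $U$. By (a), $H_c^n(Y)_s\to H^n(Y)_s$ is an isomorphism and $H_c^{n+2}(Y)_s=0$. So $V_{F,s}\cong H^n_c(Y)_s$ embeds into $H^n(\overline Y)$, and its image is primitive for every invariant K\"ahler class. This gives the variation.

Represent $\gamma$ by a closed form with compact support on $\widetilde Z_F$, and push this form down to a twisted form on $Z_F$. Its $L^2$ norm for a fixed Fubini--Study metric is bounded independently of $s$. The pull back of this metric to $\overline Y$ is a limit of invariant K\"ahler metrics. For each of them, the Hodge norm of a primitive class of middle degree is at most the $L^2$ norm of any representative. Dividing the squared norms by the degree of the covering gives the bound. \hfill$\Box$

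\begin{lemma}\label{t3.2}
Let $f$ be a quasihomogeneous singularity with $\varepsilon$-small weights $w$, and let $\Lambda\subset\Lambda_w$ be a lattice which contains the exponents of $F$. Then $G:=\Lambda^\vee/S^\vee$ is a group of diagonal symmetries of $f$, with character group $S/\Lambda$. For $\Lambda=\Lambda_w$ it is generated by the geometric monodromy.

(a) The natural map $H_F\to Ml(f)$ takes $\langle\cdot,\cdot\rangle$ to the pairing $\sum_{g\in G}I(\cdot,g\,\cdot)g$. For nonresonant $s\in S$ it identifies the polarized Hodge structure $V_{F,s}$ with the $s$-eigenspace of $G$ on $Ml(f)_\C$, up to the factor $|G|$ in the polarization.

(b) Let $B:=\{s\in\R_{>0}^{n+1}\mid\deg s<1/(3E)\}$. For $s\in S\cap B$, the piece $\FF^n$ of the Hodge filtration on the dual space of $V_{F,s}$ is spanned by $\Pi_F(\cdot,s)$.
\end{lemma}

{\bf Proof:}
The Milnor fiber is $X=\{f=1\}$. For eigenvalues different from $1$, the Hodge filtration of the singularity is that of the affine variety $X$, and $\FF^n$ is spanned by the forms $x^{b-\one}dx/df$ with $b\in\Z_{>0}^{n+1}$ and $w(b)<1$ \cite{St77}.

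(a) The intersection of $X$ with the torus is $\widetilde Z_F/2\pi iS^\vee$. On $\{x_l=0\}$ only the terms of $F$ with $a_l=0$ survive. So the flow $u\mapsto u+2\pi i\theta e_l$, which acts on $\C^{n+1}$ by diagonal matrices, preserves each torus stratum of $X\cap\{x_l=0\}$. Therefore $t_l$ acts trivially on the cohomology of these strata, and they do not contribute to a nonresonant eigenspace.

(b) If the form with exponent $b$ belongs to the character $s$, then $\sigma(b)-s\in\Lambda$ and $w(b)=\deg s$. Lemma \ref{t2.2} (b) gives $\|\sigma(b)-s\|_1<1/E$, so $\sigma(b)=s$. Conversely, $\sum s_lv_l$ has positive integer entries. \hfill$\Box$

\begin{lemma}\label{t3.3}
Let $s$ be nonresonant, and let $F,F'\in U$ have the coefficients $c_a,c_a'$.

(a) The linear forms $\Pi_F(\cdot,s+b)$, $b\in\Lambda$, are nonzero and span $V_{F,s}^*$.

(b) Let $T:V_{F,s}\to V_{F',s}$ be an isomorphism with
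\[
\Pi_{F'}(T\,\cdot,s+b)=\kappa(s+b)\,\Pi_F(\cdot,s+b)\quad\text{for all }b\in\Lambda,
\]
for some numbers $\kappa(s+b)$. Then $c'_a\,\kappa(s+a)=c_a\,\kappa(s)$ for all $a\in A$.
\end{lemma}

{\bf Proof:}
Put $\pi_b:=\Gamma(\deg(s+b))\,\Pi_F(\cdot,s+b)$. If $\deg(s+b)$ has positive real part, then $\pi_b(\gamma)$ is the integral of $e^{(s+b)\cdot u-F}du$ over $\gamma+\R\cdot\one$. Integration by parts and analytic continuation give
\begin{equation}\label{3.1}
(s_l+b_l)\,\pi_b=\sum_{a\in A}a_lc_a\,\pi_{b+a}\qquad(l=0,\dots,n).
\end{equation}
By the algebraic de Rham theorem for the affine variety $Z_F$, the $\pi_b$ span $V_{F,s}^*$. Since $s_l+b_l\neq0$, repeated use of \eqref{3.1} shows that those with $b\in\Lambda_+:=\Lambda\cap\R_{\geq0}^{n+1}$ suffice.

Filter $V_{F,s}^*$ by the degree of $b\in\Lambda_+$. By \eqref{3.1}, the graded space is a quotient of $\C[\Lambda_+]/(\partial F/\partial u_0,\dots,\partial F/\partial u_n)$. The ring $\C[\Lambda_+]$ is free of rank $\rho$ over $\C[\Z_{\geq0}^{n+1}]$. By nondegeneracy, the $\partial F/\partial u_l$ are a system of parameters of degree $1$. So the quotient ring has dimension $\rho$, and it equals the graded space. Hence $\pi_0\neq0$, and the linear relations between $\pi_0$ and the $\pi_a$, $a\in A$, are spanned by the $n+1$ relations \eqref{3.1} with $b=0$. Replacing $s$ by $s+b$ gives (a).

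For (b), pull back the $l$-th relation for $F'$. This gives
\[
s_l\,\kappa(s)\,\pi_0=\sum_aa_lc_a'\,\kappa(s+a)\,\pi_a .
\]
For $k\neq l$, the term $\pi_{e_k}$ does not occur here. Among the relations \eqref{3.1} it occurs exactly in the $k$-th one. So this relation is $\kappa(s)$ times the $l$-th relation for $F$. Every $a\in A$ has a nonzero coordinate, and (b) follows. \hfill$\Box$

\section{Uniform estimates near the boundary}\label{c4}

\begin{notations}\label{t4.1}
(a) Choose a normal crossing compactification of $U$. In a polydisk chart, write the boundary coordinates as $q_j=e^{2\pi iz_j}$ with $z_j=x_j+iy_j$, $j=1,\dots,m$. A \emph{sector} is a set
\[
0\leq x_j\leq1,\qquad y_1\geq\dots\geq y_m\geq1,
\]
where the other coordinates range over a smaller closed polydisk. Finitely many sectors cover $U$. We trivialize the local system of the $H_F$ on each of them. For $l\in\Z^m$ put $y^l:=\prod_j(y_j/y_{j+1})^{l_j}$, where $y_{m+1}:=1$.

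(b) A \emph{bound} is a function $\KK(s)=C/|\Delta(s)|\geq1$, where $C$ is a constant and $\Delta\in R$ is a nonzero multiple of $\Delta_0$. We write $X\prec Y$ if there is a bound with $X\leq\KK\,Y$ for all rational $s$ with $\Delta(s)\neq0$ and at all points under consideration. The letters $C$, $\Delta$ and $\KK$ may change from line to line, $\Delta$ being replaced by a multiple.
\end{notations}

\begin{theorem}\label{t4.2}
For each sector there are $\gamma_1,\dots,\gamma_\rho\in H_F$ and positive functions $\lambda_1,\dots,\lambda_\rho$ on the sector, all independent of $s$, such that $\prod\lambda_i=1$ and such that the numbers $h_{ik}:=h_{F,s}(\gamma_i,\gamma_k)$ satisfy
\[
|h_{ik}|\prec\lambda_i,\qquad 1\prec\det(h_{ik}).
\]
\end{theorem}

{\bf Proof:}
The proof has five steps. Results on real variations are applied to $V_{F,s}\oplus\overline{V_{F,s}}$. Only finitely many tuples of Hodge numbers occur, and we treat them one at a time.

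\medskip
{\bf Step 1: The basis.}
Let $K$ be the fraction field of $R$. Let $M_1,\dots,M_m$ be the local monodromies on $H_F\otimes_RK$, and let $N_j$ be the logarithm of the unipotent part of $M_j$. Let $W^j$ be the weight filtration of $N_1+\dots+N_j$, centered at $0$. Outside the zeros of some $\Delta$, these data specialize to the corresponding data on $V_{F,s}$.

For rational $s$, the $W^j$ have a common splitting \cite{CKS86}\cite{Ka85}. This is a condition on the dimensions of finitely many sums and intersections, so it holds over $K$ too. Choose $\gamma_1,\dots,\gamma_\rho\in H_F$ which form a $K$-basis adapted to such a splitting. If $\gamma_i$ has the multiweight $l$, put $\lambda_i:=y^l$. Then $\prod\lambda_i=1$, because weight filtrations are symmetric. Also
\[
\det(h_{ik})=|\det(\langle\gamma_i,\gamma_k\rangle)(s)|\succ1 .
\]

Let $|\cdot|$ be the norm for which the $\gamma_i$ are orthonormal. By lemma \ref{t3.1} (b) and this determinant bound, the Hodge norm $\|\cdot\|$ at a fixed point of $U$ agrees with $|\cdot|$ up to a bound. Period maps are Lipschitz for the Poincar\'e metric, with a constant depending only on the Hodge numbers \cite{Sch73}. Therefore
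\begin{equation}\label{4.1}
\hat y^{-C}|\cdot|\prec\|\cdot\|_z\prec\hat y^{\,C}|\cdot|\qquad(0\leq x_j\leq1,\ y_j\geq1),
\end{equation}
where $\hat y:=\max y_j$.

Fix $i$ and $k$, and let $l$ be the multiweight of $\gamma_i$. We must show $|h_{ik}|\prec y^l$. We freeze the other coordinates and use only \eqref{4.1} and the matrices of $Q$ and of the $M_j$. We argue by induction on $m$, the case $m=0$ being clear. If $y_m$ is less than a given bound, we freeze $z_m$ as well. Then \eqref{4.1} persists for the first $m-1$ variables, and the induction hypothesis applies. So we may assume that $y_m$ exceeds a bound of our choice.

\medskip
{\bf Step 2: Nilpotent orbits.}
Let $\FF$ be a flag in $V_{F,s}$ with Pl\"ucker vectors $\psi=(\psi_p)$, $\psi_p\in\det\FF^p$. Write $zN=\sum z_jN_j$. If $e^{zN}\FF$ is a Hodge filtration, then its Hodge metric is obtained from $Q$ and an integral combination of the $Q$-orthogonal projections to the $e^{zN}\FF^p$. By Cramer's rule, its value on $(\gamma_i,\gamma_k)$ is $P(\psi,z)/D(\psi,z)$, where
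\[
D(\psi,z):=\prod_pQ(e^{zN}\psi_p,e^{zN}\psi_p).
\]
Here $P$ and $D$ are polynomials of bounded degree in $\psi,\overline\psi,x,y$ with coefficients of size $\prec1$, and $D$ does not depend on $x$. Put $d_j:=\sum_{a>0}a^2\dim\Gr_a^{W^j}$. If $e^{zN}\FF$ is a nilpotent orbit, then the following two facts hold. No uniformity is claimed in them.

\begin{list}{}{}
\item[(N1)] $|D|$ lies between two positive multiples of $y^d$ for $y_1\geq\dots\geq y_m\gg0$.
\item[(N2)] For each $j$, the degrees of $D$ and $P$ in $(y_1,\dots,y_j)$ are at most $d_j$ and $d_j+l_j$, respectively.
\end{list}

Indeed, $\FF,W^1,\dots,W^m$ have a common splitting, and a vector $\gamma$ of multiweight $a$ has $\|e^{zN}\gamma\|^2$ comparable to $y^a$ (\cite[Theorem 5.21]{CKS86} and \cite{Ka85}). Apply this to exterior powers. Then $|D|$ is comparable to the monomial whose $j$-th exponent is $\sum_{a,p}ap\dim\Gr_\FF^p\Gr_a^{W^j}$. The isomorphism $(N_1+\dots+N_j)^a:\Gr_a^{W^j}\to\Gr_{-a}^{W^j}$ shifts the Hodge numbers by $a$, so this exponent is $d_j$. This gives (N1) and the claim on $D$ in (N2).

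For the claim on $P$, multiply $y_1,\dots,y_j$ by a common factor $\eta\to\infty$. This is a nilpotent orbit in one variable, whose logarithm $N$ has the weight filtration $W^j$. By the $SL_2$-orbit theorem \cite[Theorem 5.13]{Sch73}\cite[Theorem 3.25]{CKS86}, its Hodge metric is
\[
\sum_a\eta^a\,h_1\bigl((g\gamma)_a,(g\gamma')_a\bigr),\qquad g=1+\sum_{b\geq1}g_b\eta^{-b},\quad(\operatorname{ad}N)^{b+1}g_b=0 .
\]
Here $h_1$ is a fixed metric, and the subscript $a$ refers to a splitting of $W^j$. The operator $g_b$ raises weights by at most $b$. So $(g\gamma_i)_a=O(\eta^{l_j-a})$, and the sum is $O(\eta^{l_j})$ for $\gamma=\gamma_i$. This proves (N2).

\medskip
{\bf Step 3: The speed of convergence to the limit.}
Return to the variation. The curvature of the line bundle $\det\FF^p(z)$ lies between $0$ and $C\,dd^c\chi$, where $\chi:=-\sum\log y_j$. Its extension by zero across the boundary is a closed positive current of bounded mass, by the theorem of Skoda and El Mir. On a smaller polydisk it therefore has a plurisubharmonic potential $\chi_p$ whose $L^1$ norm is bounded by a constant. The function $C\chi-\chi_p$ is plurisubharmonic too. So both functions are bounded above by a constant for $y_j>1/2$.

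Multiplied by $e^{\chi_p}$, the metric on $\det\FF^p(z)$ is flat. A multivalued flat unit section is a holomorphic frame $\phi_p$ with $C^{-1}\leq\|\phi_p\|\leq C\hat y^{\,C}$ for $y_j\geq1$. Put $\psi_p(z):=e^{-zN}\phi_p(z)$. By \eqref{4.1},
\begin{equation}\label{4.2}
\hat y^{-C}\prec|\psi_p(z)|\prec\hat y^{\,C}.
\end{equation}
The shift $z_j\mapsto z_j+1$ multiplies $\psi_p$ by the semisimple part of $M_j$ and by a scalar of modulus $1$.

The eigenvalues of $M_j$ on exterior powers have modulus $1$. The discriminants over $K$ of the squarefree characteristic polynomials show that different eigenvalues have distance $\succ1$ and that the projections to the eigenspaces have size $\prec1$. By \eqref{4.2}, each joint eigencomponent of $\psi_p$ has the form $q^\alpha g(q)$, with $\alpha\in[0,1)^m$ and $g$ holomorphic across the boundary. The maximum principle gives $|g|\prec1$. By the lower bound in \eqref{4.2}, for each $j$ some nonzero component has $\alpha_j=0$. Hence all nonzero $\alpha_j$ are $\succ1$.

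Consequently the limits $\psi^{(j)}$ of $\psi=\psi^{(0)}$ for $y_1,\dots,y_j\to\infty$ exist. They depend only on $z_{j+1},\dots,z_m$, and
\begin{equation}\label{4.3}
|\psi^{(j)}|\leq\KK,\qquad|\psi^{(j-1)}-\psi^{(j)}|\leq\KK e^{-y_j/\KK}.
\end{equation}
Comparison with \eqref{4.2} along $y_1=\dots=y_j$ shows $\psi_p^{(j)}\neq0$. Taking all $y_j$ equal to a large bound shows $|\psi_p^{(m)}|\succ1$. By the nilpotent orbit theorem \cite[Theorem 4.12]{Sch73}, $e^{zN}\psi^{(j)}$ is a nilpotent orbit in $z_1,\dots,z_j$.

\medskip
{\bf Step 4: A uniform version of (N1).}
We claim that there is a bound $\KK$ with
\begin{equation}\label{4.4}
|D(\psi^{(m)},z)|\geq y^d/\KK\qquad\text{for }y_1\geq\dots\geq y_m\geq\KK .
\end{equation}
Put $N:=\sum N_j$ and fix a large integer $C_0$. For $\beta\geq1$ let $\NN(s,\beta)$ be the set of flags $\FF$ with the following three properties: $N_j\FF^p\subset\FF^{p-1}$ for all $j$; the flag $e^{i\eta N}\FF$ is a Hodge filtration polarized by $Q$ for all $\eta>\beta$; and its metric at $\eta=2\beta$ lies between $\beta^{-C_0}|\cdot|^2$ and $\beta^{C_0}|\cdot|^2$.

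On the diagonal $z_j=i\eta$, the estimates \eqref{4.1}--\eqref{4.3} give
\[
\|e^{zN}\psi_p^{(m)}-\phi_p\|\leq\KK\eta^Ce^{-\eta/\KK}\|\phi_p\| .
\]
So the flag of $\psi^{(m)}$ lies in $\NN(s,\beta)$ as soon as $\beta$ exceeds a suitable bound.

The set $\NN(s,\beta)$ is compact, by the Lipschitz property of period maps. Each of its members defines with $W^m$ a mixed Hodge structure polarized by $N$ \cite[Theorem 6.16]{Sch73}. All positive combinations of the $N_j$ have the weight filtration $W^m$, so by continuity they polarize it as well. Hence the member generates a nilpotent orbit in all $m$ variables \cite[(4.66)]{CKS86}.

Normalize the Pl\"ucker vectors to length $1$. By (N2), $D/y^d$ is a polynomial in the ratios $y_{j+1}/y_j\in[0,1]$, and it depends continuously on the flag. By (N1) it has no zero on the face $1/y_m=0$. By compactness, the infimum $\beta'(s,\beta)$ of the numbers $b\geq1$ with
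\[
|D|\geq y^d/b\quad\text{on }\NN(s,\beta)\times\{y_1\geq\dots\geq y_m\geq b\}
\]
is finite for rational $s$ with $\Delta(s)\neq0$.

The definition of $\beta'$ involves only the matrices of $Q$ and of the $N_j$. So $\beta'$ is a semialgebraic function, defined over $\Q$, of $\beta$ and of the point $s$ in the product of circles $\R^{n+1}/\Lambda$. Where it is finite, it satisfies a nontrivial polynomial equation with coefficients in $R[\beta]$. For a sufficiently large bound $\beta$, the leading coefficient has size $\succ1$, and the others have size $\prec1$. So $\beta'\prec1$. This proves \eqref{4.4}.

\medskip
{\bf Step 5: Conclusion.}
Consider $P(\psi^{(j-1)},z)-P(\psi^{(j)},z)$ as a polynomial in $y_1,\dots,y_{j-1}$. It satisfies the first $j-1$ degree conditions in (N2). By \eqref{4.3}, its coefficients have size at most $\KK y_j^Ce^{-y_j/\KK}$. On the sector, the difference is therefore at most $\KK y_j^Ce^{-y_j/\KK}y^{d+l}$. The same holds for $D$, with $y^d$ in place of $y^{d+l}$.

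Sum over $j$, and use (N2) and \eqref{4.4} for $\psi^{(m)}$. If $y_m$ exceeds a suitable bound, we get $|P(\psi,z)|\prec y^{d+l}$ and $|D(\psi,z)|\succ y^d$. Thus $|h_{ik}|\prec y^l$. \hfill$\Box$

\medskip
The next lemma uses the o-minimal structure $\R_{an,exp}$ \cite{DM94}.

\begin{lemma}\label{t4.3}
There is a nonempty open box $B_0\subset B$ such that, for each sector, the functions $\Pi_F(\gamma_i,s)$ on the product of the sector with $B_0$ are definable in $\R_{an,exp}$.
\end{lemma}

{\bf Proof:}
Near a general point of $B$, the eigenvalues $e^{2\pi i\alpha(s)}$ of the $M_j$, the projections to the generalized eigenspaces and the $N_j$ are holomorphic in $s$. The functions $\alpha(s)$ are real for rational $s$, hence for real $s$. Choose commuting holomorphic logarithms of the $M_j$, and multiply the vector of periods by $\exp(-\sum z_j\log M_j)$. The result is single-valued and holomorphic in $(q,s)$ off the boundary.

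For each $s$ it is meromorphic along the boundary, because the Gauss--Manin connection is regular. By Baire's theorem and the identity theorem, the pole order is bounded independently of $s$. So over a small box, the periods are polynomials in restricted analytic functions and in $q_j^{-1}$, $z_j$ and $e^{2\pi i\alpha(s)z_j}$. These functions are definable, because $\alpha(s)$ is real and $x_j$ is bounded. \hfill$\Box$

\section{Torelli results for the quasihomogeneous singularities}\label{c5}

By lemma \ref{t3.2}, the eigenspaces of $M_h$ are indexed by $S/\Lambda_w$. We call an eigenspace \emph{nonresonant} if its index is nonresonant.

\begin{theorem}\label{t5.1}
Let $f$ and $f'$ be quasihomogeneous singularities with the same $\varepsilon$-small weights. Let $T:Ml(f)\to Ml(f')$ be an isomorphism which respects the Seifert forms and the Hodge filtrations. Then there are a diagonal linear map $\varphi$ with $f=f'\circ\varphi$ and a sign such that $T=\pm\varphi_{hom}$ on the sum of the nonresonant eigenspaces.
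\end{theorem}

{\bf Proof:}
Suppose that $(f_\nu,f_\nu',T_\nu)$ is a sequence of counterexamples with $\varepsilon_\nu\to0$. Fix a nonprincipal ultrafilter, to which the words \emph{almost all} refer. We may assume that $\Lambda=\Lambda_w$ is constant and that $F_\nu$ and $F_\nu'$ lie in two fixed sectors. Primes refer to the second sector. We often omit the index $\nu$.

Let $G_\infty$ be the ultraproduct of the groups $G_\nu=\Lambda^\vee/S_\nu^\vee$. The lattice $S_\nu$ has a basis of vectors of norm at most $2\varepsilon_\nu$. So $\Lambda^\vee$ embeds into $G_\infty$, and
\begin{equation}\label{5.1}
\Z[G_\infty]\text{ is a free }R\text{-module.}
\end{equation}
Call a sequence of elements of the rings $\Z[G_\nu]$ \emph{bounded} if its values at all characters are bounded by a constant. By Parseval's identity, the sum of the squares of the coefficients is then bounded. So bounded sequences, up to equality for almost all $\nu$, are the same as elements of $\Z[G_\infty]$.

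\medskip
{\bf Step 1: The matrix of $T$ is bounded.}
For $s\in S_\nu$ with $\Delta(s)\neq0$, the map $T:V_{F,s}\to V_{F',s}$ is an isometry for the Hodge metrics. With the bases from theorem \ref{t4.2}, write
\[
T\gamma_k=\sum_jT_{jk}(s)\gamma_j',\qquad T^{-1}\gamma_i'=\sum_jT'_{ji}(s)\gamma_j .
\]
The pairings $\langle T\gamma_k,\gamma_i'\rangle$, formed in the Milnor lattice, lie in $\Z[G_\nu]$. By Cramer's rule there is a fixed $\Delta$ such that $\Delta T_{jk}$, extended by $0$ where $\Delta$ vanishes, is an element of $\Z[G_\nu]$. The same holds for $\Delta T'_{ji}$.

The matrix $(h_{ik}/\sqrt{\lambda_i\lambda_k})$ has entries of size $\prec1$ and determinant $\succ1$. So up to a bound, $h$ is the diagonal metric with entries $\lambda_i$. This gives $|T'_{ji}|^2\prec\lambda_i'/\lambda_j$. If $\lambda_i'/\lambda_j$ tends to $0$ along the ultrafilter, then Parseval's identity shows $\Delta T'_{ji}=0$ for almost all $\nu$. Otherwise $\lambda_j\leq C\lambda_i'$ for almost all $\nu$. Therefore
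\[
\Bigl|\sum_jT_{jk}h'_{ji}\Bigr|=|h(\gamma_k,T^{-1}\gamma_i')|\prec\sum_j|T'_{ji}|\,\lambda_j\prec\lambda_i' .
\]
The matrix $(h'_{ji}/\lambda_i')$ also has entries of size $\prec1$ and determinant $\succ1$. Hence $|T_{jk}|\prec1$. We now fix $\Delta$ such that $(\Delta T_{jk})$ is bounded. It is a matrix $P$ over $\Z[G_\infty]$.

\medskip
{\bf Step 2: Passage to all characters.}
Let $G^0\subset G_\infty$ be the group generated by $\Lambda^\vee$ and the elements which occur in $P$. Let $\Xi$ be its character group, a compact Lie group. For almost all $\nu$ there is a homomorphism $G^0\to G_\nu$ which extends $\Lambda^\vee\to G_\nu$ and takes $P$ to $(\Delta T_{jk})$. Each nontrivial element of $G^0$ has a nontrivial image for almost all $\nu$. By Weyl's criterion, the characters of $G_\nu$ become dense in $\Xi$.

Let $Y$ be the real analytic manifold of pairs $(s,\xi)\in\R^{n+1}\times\Xi$ such that $\xi$ restricts to the character $s$ of $\Lambda^\vee$. It is a covering of $\Xi$, and it is a bundle with compact fibers over $\R^{n+1}$. So it has finitely many components, and each of them maps onto $\R^{n+1}$. Consider the analytic subset $Y_\nu\subset Y$ where the two row vectors
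\[
\bigl(\Pi_{F_\nu}(\gamma_k,s)\bigr)_k\qquad\text{and}\qquad\bigl(\Pi_{F'_\nu}(\gamma_j',s)\bigr)_j\cdot P(\xi)
\]
are linearly dependent. As $T$ respects $\FF^n$, lemma \ref{t3.2} (b) shows that $Y_\nu$ contains all $(s,\xi)$ for which $s\in B$ and $\xi$ is a character of $G_\nu$.

We claim $Y_\nu=Y$ for almost all $\nu$. Otherwise there is a component of $Y$ in which $Y_\nu$ is nowhere dense for almost all $\nu$. Let $Y^0$ be its part over $B_0$. By lemma \ref{t4.3}, the sets $Y_\nu\cap Y^0$ belong to one definable family. For each $\delta>0$, this family has a nowhere dense member which is $\delta$-dense in $Y^0$. Choose such a member $Y(\delta)$ definably in $\delta$. The set $\{(y,\delta)\mid y\in Y(\delta)\}$ has dimension at most $\dim Y^0$, and its frontier contains $Y^0\times\{0\}$. This is impossible, since the frontier of a definable set has smaller dimension than the set.

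So for almost all $\nu$, the hypothesis of lemma \ref{t3.3} (b) holds for every $s\in S_\nu$ with $\Delta(s)\neq0$. The numbers $\kappa(s)$ are nonzero by lemma \ref{t3.3} (a).

\medskip
{\bf Step 3: The polynomials agree.}
Lemma \ref{t3.3} (b) shows that $F$ and $F'$ have the same exponents. Let $\Lambda'\subset\Lambda$ be the lattice which they generate. The lemma also shows that $b\mapsto\kappa(s+b)/\kappa(s)$ is a character of $\Lambda'$ which is independent of $s$ and takes $a$ to $c_a/c_a'$. Write it as $e^{b\cdot u_0}$. Then $F'(u+u_0)=F(u)$. The translation by $u_0$ is a diagonal map $\varphi$ with $f=f'\circ\varphi$, and it multiplies the periods by $e^{s\cdot u_0}$.

Replace $T$ by $\varphi_{hom}^{-1}T$. Then $f'=f$, and $\kappa$ is periodic under $\Lambda'$. We may assume that $\Lambda'$ is independent of $\nu$. From now on, $R$, $G_\nu$, $G_\infty$, $V_{F,s}$, $\rho$ and the pairing are formed with $\Lambda'$. Property \eqref{5.1} persists. The map $T$ commutes with a subgroup of $G_\nu$ of index $k:=[\Lambda:\Lambda']$. By lemma \ref{t3.3} (a), $T$ acts on $V_{F,s}$ by the scalar $\kappa(s)$ whenever $\Delta(s)\neq0$. This scalar has modulus $1$.

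\medskip
{\bf Step 4: The scalars come from a symmetry.}
For nonresonant $s\in S_\nu$, let $\tau(s)$ be the trace of the compression of $T$ to $V_{F,s}$. Let $\widetilde T$ be the sum of the $k$ conjugates $gTg^{-1}$, where $g$ runs through coset representatives. It commutes with $G_\nu$ and has the trace $k\tau(s)$ on $V_{F,s}$.

By lemma \ref{t3.1} (a) there are fixed elements $\alpha_i,\beta_i\in H_F$ such that the map $\gamma\mapsto\sum\langle\gamma,\alpha_i\rangle\beta_i$ on $H_F[1/\Delta_0]$ is multiplication by a power of $\Delta_0$. The expression $\Delta_0\sum\langle\widetilde T\beta_i,\alpha_i\rangle$ shows that $k\delta\tau$ is a bounded sequence in $\Z[G_\nu]$, for a positive power $\delta$ of $\Delta_0$. So $k^2|\delta|^2(|\tau|^2-\rho^2)$ is an element of $\Z[G_\infty]$. It is annihilated by $\Delta$, so it vanishes by \eqref{5.1}. The spaces $V_{F,s}$ are mutually orthogonal and $T$ is unitary. Hence $T$ acts on every nonresonant $V_{F,s}$ by a scalar $\kappa(s)$ of modulus $1$.

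A perfect pairing on a projective module of positive rank takes values which generate the unit ideal. So we can make a new choice of $\alpha_i,\beta_i$ such that $\delta:=\Delta_0\sum\langle\beta_i,\alpha_i\rangle$ is a positive power of $\Delta_0$. Then $\theta:=\Delta_0\sum\langle T\beta_i,\alpha_i\rangle$ has the values $\kappa\delta$. It is bounded, and $\theta\overline\theta=\delta\overline\delta$ in $\Z[G_\infty]$. Here the bar inverts the group elements.

In an integral group ring, the coefficient of $1$ in $\theta\overline\theta$ is the sum of the squares of the coefficients of $\theta$. Let $1-t$ be one of the factors of $\delta$. Then $\theta$ maps to $0$ in $\Z[G_\infty/\langle t\rangle]$, so it is divisible by $1-t$. By \eqref{5.1} we can cancel this factor. Repeating the argument gives $\theta=\delta\theta'$ with $\theta'\overline{\theta'}=1$. Thus $\theta'=\pm g$ for some $g\in G_\infty$.

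So for almost all $\nu$, the map $T$ agrees up to one sign with a diagonal symmetry of $f$ on all nonresonant eigenspaces. This contradicts the choice of the sequence. \hfill$\Box$

\section{Brieskorn lattices and Torelli results for the $\mu$-homotopy classes}\label{c6}

We use the $V$-filtration, the spaces $C^\alpha$ of elementary sections and the order $\alpha(\omega)$ of $s[\omega]$ as in \cite[section 7]{GH18}. Put $\omega_0:=dx_0\cdots dx_n$ and $|w|:=\sum w_i$. The weights $w$ are $\varepsilon$-small.

\begin{lemma}\label{t6.1}
Let $f_0$ be quasihomogeneous with weights $w$. In suitable coordinates, every singularity in its $\mu$-homotopy class is semiquasihomogeneous with weights $w$.
\end{lemma}

{\bf Proof:}
The property is open in $\mu$-constant families \cite{Va82}. We show that it is closed. Let $g$ be a limit, in such a family, of singularities which have it.

For $p\in\C\{x\}$ put $o(p):=\alpha(p\,\omega_0)+1-|w|$. For $\beta\leq1/2$ put $I_\beta:=\{p\mid o(p)\geq\beta\}$. The codimension of $I_\beta$ is determined by the spectrum, which is constant. It is the number of monomials of weighted degree less than $\beta$. So $I_\beta$ is the kernel of a continuous family of linear maps of constant rank, and it varies continuously. For a semiquasihomogeneous singularity it consists of the germs of weighted order at least $\beta$. In the limit we obtain
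\begin{equation}\label{6.1}
I_\beta^2\subset I_{2\beta}\ \text{ for }\beta\leq1/4,\qquad I_\beta\subset\mathfrak m^2\ \text{ for }\beta>\max w_i .
\end{equation}

Let $v$ run through the exceptional divisors of an embedded resolution of $g$, regarded as valuations with $v(g)=1$. Let $\ld(v)$ be the log discrepancy, scaled in the same way. By \cite[\S4]{Va81},
\begin{equation}\label{6.2}
o(p)+|w|=\min_v\bigl(v(p)+\ld(v)\bigr)
\end{equation}
whenever one side is less than $1$. In particular, $\min\ld(v)=|w|$.

Only one divisor $v_0$ attains this minimum. Indeed, $M_h$ is semisimple, so the reduced Bernstein polynomial has simple roots \cite{Ma75}. By the functional equation, the first pole $\lambda=-|w|$ of the distribution $|g|^{2\lambda}$ is simple. Hence no two minimizing divisors meet. But their union is connected \cite[Theorem 7.4]{Ko97}.

Suppose that $o(p)=\beta\leq1/4$, and let $v$ attain the minimum in \eqref{6.2}. By \eqref{6.1} we have $2v(p)+\ld(v)\geq2\beta+|w|$, so $\ld(v)\leq|w|$ and $v=v_0$. Therefore $I_\beta=\{p\mid v_0(p)\geq\beta\}$ for $\beta\leq1/4$.

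Choose $y_i$ with $v_0(y_i)=w_i$, and take $\beta$ slightly larger than $\max w_i$. By lemma \ref{t2.2} (b), the monomials in $y$ of weighted degree less than $\beta$ have different values. So they form a basis of $\C\{x\}/I_\beta$. By \eqref{6.1}, the $y_i$ are coordinates. Since $\ld(v_0)=\sum v_0(y_i)$, the valuation $v_0$ is the monomial valuation with weights $w$. So $g$ has weighted order $1$ in these coordinates. A germ of weighted order $1$ with $\mu=\prod(1/w_i-1)$ is semiquasihomogeneous \cite{FT04}. \hfill$\Box$

\medskip
Let $g$ be semiquasihomogeneous with principal part $f$. The family $f+t(g-f)$ identifies $Ml(g)$ with $Ml(f)$. Under this identification \cite[lemma 7.20]{GH18},
\begin{equation}\label{6.3}
s_g[\omega]=\sum_{k\geq0}\frac{(-\partial_\tau)^k}{k!}\,s_f[(g-f)^k\omega].
\end{equation}
For a weighted homogeneous form $\omega$, the section $s_f[\omega]$ is elementary. So $H_0''(g)$ and $H_0''(f)$ have the same graded pieces, and $g$ and $f$ have the same Hodge filtration. An element of $G_\Z$ which respects this filtration preserves the Hodge metric. It therefore has finite order.

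\begin{lemma}\label{t6.2}
Let $g$ and $g'$ be semiquasihomogeneous with weights $w$ and with the same principal part $f$. Suppose that $T\in G_\Z(f)$ maps $H_0''(g)$ to $H_0''(g')$ and is the identity on the nonresonant eigenspaces. Then $g=g'\circ\varphi$ for a coordinate change with $\varphi_{hom}=\id$.
\end{lemma}

{\bf Proof:}
Fix a monomial basis of the Jacobi algebra of $f$. By \cite[12.6]{AGV85}, coordinate changes of the form $\id+(\text{terms of higher weight})$ turn $g-f$ and $g'-f$ into combinations of basis monomials of weighted degree greater than $1$. Such coordinate changes form a connected group, so they induce the identity on $Ml(f)$. We claim that now $g=g'$. Otherwise let $p$ be the lowest part of $g'-g$, of weighted degree $1+q$. It is nonzero in the Jacobi algebra.

The map $T$ preserves $\LL:=H_0''(f)$ and has finite order. Choose a $T$-stable complement $\UU$ of $\LL$ in $V^{>-1}$ which is spanned by elementary sections. Then $H_0''(g)$ and $H_0''(g')$ are the graphs of linear maps $c,c':\LL\to\UU$ which strictly increase the order, and $c'=TcT^{-1}$.

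Let $\omega$ be a monomial form with $s_f[\omega]\in C^\alpha$. Add terms of higher weight to $\omega$ such that its section for $g$ becomes $s_f[\omega]+c(s_f[\omega])$ modulo $V^{>\alpha+q}$. By \eqref{6.3}, its section for $g'$ differs from this by $-\partial_\tau s_f[p\,\omega]$ modulo $V^{>\alpha+q}$. Therefore
\begin{equation}\label{6.4}
(c'-c)(s_f[\omega])\equiv-\pr_\UU\partial_\tau s_f[p\,\omega]\mod V^{>\alpha+q}.
\end{equation}

There is a monomial whose product with $p$ is a nonzero element of the socle of the Jacobi algebra. Write this monomial as $x^bx^{b'}$ as in lemma \ref{t2.2} (d), and take $\omega=x^b\omega_0$. The socle has the weighted degree $n+1-2|w|$. So modulo $\Z$ we have $\alpha\equiv w(b+\one)$ and $\alpha+q\equiv-w(b'+\one)$. Hence $T$ is the identity on $C^\alpha$ and on $C^{\alpha+q}$, and the left side of \eqref{6.4} has no component in $C^{\alpha+q}$.

Thus $s_f[p\,\omega]\in\partial_\tau^{-1}H_0''(f)$. This means that $p\,x^b$ lies in the Jacobi ideal, which contradicts the choice of the monomial. \hfill$\Box$

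\begin{lemma}\label{t6.3}
Let $f$ be quasihomogeneous with weights $w_i=1/a_i$, $a_i\in\Z$. Suppose that $T\in G_\Z(f)$ has finite order and is the identity on the nonresonant eigenspaces. Then $T=\id$.
\end{lemma}

{\bf Proof:}
Deform $f$ to $\sum x_i^{a_i}$ through quasihomogeneous singularities. By \cite{Ph65},
\[
Ml(f)\cong\bigotimes_iH_i,\qquad H_i=\Z[X_i]/(1+X_i+\dots+X_i^{a_i-1}).
\]
The element $t_i$ is a power of $M_h$, and it acts as $X_i^E$. The hypothesis says that $T$ is the identity on $\prod_{i\leq n}(1-t_i)Ml(f)$. We remove the factors one at a time.

Put $H':=\prod_{i<k}(1-t_i)Ml(f)$, and suppose that $T$ is the identity on $(1-t_k)H'$. Then $(T-\id)H'\subset\ker(1-t_k)$. The lattice $H'$ is the tensor product of $H_k$ with another lattice. Let $b:=\gcd(E,a_k)$. The kernel of $1-t_k$ on $H_k$ is $\Psi H_k$, where
\[
\Psi:=1+X_k^b+X_k^{2b}+\dots+X_k^{a_k-b}.
\]
So $(T-\id)H'\subset\Psi H'$. On the torsion-free quotient of $H'/(1-t_k)H'$, the element $\Psi$ acts as the integer $a_k/b\geq3$. By Minkowski's lemma, a lattice automorphism of finite order which is congruent to the identity modulo such an integer is the identity. So $T$ is the identity on this quotient and on $(1-t_k)H'$. As it has finite order, it is the identity on $H'$. \hfill$\Box$

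\medskip
{\bf Proof of theorem \ref{t1.2}:}
If $m(n,r)$ is large, the weights of $f_0$ are $\varepsilon$-small. Part (a) is lemma \ref{t6.1}.

Let $g$ and $g'$ lie in the class of $f_0$, and let $T:Ml(g)\to Ml(g')$ respect the Seifert forms and the Brieskorn lattices. By (a), we may assume that $g$ and $g'$ are semiquasihomogeneous with weights $w$. Then $T$ respects the Hodge filtrations of the principal parts. Take $\varphi$ and the sign from theorem \ref{t5.1}. Replace $g'$ by $g'\circ\varphi$, and $T$ by $\pm\varphi_{hom}^{-1}T$. Now lemma \ref{t6.2} applies and proves (b).

In the situation of (c), lemma \ref{t6.3} shows that the new map $T$ is the identity. So by lemma \ref{t6.2}, the original map $T$ is induced, up to sign, by a right equivalence. \hfill$\Box$

\medskip
{\bf Proof of corollary \ref{t1.3}:}
The eigenvalues of $M_h$ for $\sum x_i^{a_i}$ are the numbers $\exp(2\pi i\sum b_j/a_j)$ with $0<b_j<a_j$. So their multiplicities are at most
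\[
\frac{a_0\cdots a_n}{\lcm(a_0,\dots,a_n)}\leq\prod_{i<j}\gcd(a_i,a_j).
\]
In (a), the left side is $d^n$, and theorem \ref{t1.2} applies with $r=d^n$.

For (b), fix $k$. The tuples in which some $\gcd(a_i,a_j)$ exceeds $k$ have upper density at most $\binom{n+1}{2}\sum_{l>k}l^{-2}$. Among the other tuples, theorem \ref{t1.2} covers all those for which $\min a_i$ exceeds a constant depending on $n$ and $k$. This leaves out a set of density zero. Now let $k\to\infty$. \hfill$\Box$

\end{document}
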